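\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Ob}{\mathcal{O}}
\newcommand{\nn}{\mathbf{n}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Lsp}{Lsp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{lemm}[theo]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\theoremstyle{remark}
\newtheorem{rema}[theo]{Remark}
\numberwithin{equation}{section}

\title{Robin Spectral Rigidity of Sinai Billiards}
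\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study $C^1$ deformations of Sinai billiard tables which preserve the eigenvalues of the Laplacian with Neumann or Robin boundary conditions. The obstacles, the lattice and the Robin function may all vary. We show that the table can only move rigidly. This holds for every planar table and for every table with finite horizon in higher dimensions, with no assumption of symmetry, analyticity or genericity. The main step is to show that the Poisson relation is an equality for every Sinai table, even when closed rays graze the obstacles or have equal lengths. For this we split the wave trace into terms which vanish before their only singularity, and we determine their sign from the Green's function at imaginary frequency.
\end{abstract}

\maketitle

\section{Introduction}
The purpose of this paper is to show that a Sinai billiard table cannot be deformed without changing its Neumann spectrum. The same is true for Robin conditions, even if the Robin function is changed along with the table. We first fix the setting.

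Let $n\ge2$ and let $\Gamma$ be a discrete group of isometries of $\R^n$ with compact quotient. Denote its lattice of translations by $\Lambda$. Let $(\Ob_i)_{i\in I}$ be a nonempty, locally finite, $\Gamma$-invariant family of disjoint compact convex bodies, whose boundaries are smooth with positive principal curvatures. We assume that $\Gamma$ acts freely on $I$. We put $D=\R^n\setminus\bigcup\Ob_i$ and call $\Omega=D/\Gamma$ a \emph{Sinai table}. If $\Gamma=\Lambda$, this is a flat torus with convex holes. If $\Gamma$ is generated by the reflections in the walls of a box, it is a box with convex holes. The table has \emph{finite horizon} if every line meets the interior of an obstacle.

Given a real, smooth, $\Gamma$-invariant function $K$ on $\partial D$, we consider the problem
\begin{equation}\label{PDE}
\begin{cases}
-\Delta u=\lambda^2u & \text{in } D,\\
\partial_\nu u=Ku & \text{on }\partial D,\\
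u\circ g=u & \text{for } g\in\Gamma,
\end{cases}
\end{equation}
where $\nu$ is the outward normal of $D$. On the walls of a box, the last line is the Neumann condition. We write $\Spec(\Omega,K)$ for the eigenvalues $\lambda_j^2$, counted with multiplicity.

A \emph{$C^1$ deformation} is a family of Sinai tables $\Omega_\eps=D_\eps/\Gamma_\eps$, $0\le\eps<\eps_0$, with $D_\eps=\varphi_\eps(D_0)$ and $\Gamma_\eps=\varphi_\eps\Gamma_0\varphi_\eps^{-1}$. Here the $\varphi_\eps$ are diffeomorphisms of $\R^n$, $\varphi_0=\mathrm{Id}$, and $\eps\mapsto\varphi_\eps$ is $C^1$ with values in $C^\infty$. Our main result is the following.

\begin{theo}\label{main}
Let $\Omega_\eps$ be a $C^1$ deformation of Sinai tables, with arbitrary Robin functions $K_\eps$. If $n\ge3$, assume that the tables have finite horizon. If $\Spec(\Omega_\eps,K_\eps)$ does not depend on $\eps$, then there are rigid motions $h_\eps$ such that $D_\eps=h_\eps(D_0)$ and $\Gamma_\eps=h_\eps\Gamma_0h_\eps^{-1}$.
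\end{theo}

Taking $K_\eps=0$ and $\Gamma_\eps$ a reflection group, we get a statement about ordinary drums.

\begin{coro}
Let $\Omega_\eps\subset\R^2$ be a $C^1$ family of rectangles, each with finitely many disjoint, smooth, positively curved convex holes in its interior. If the $\Omega_\eps$ have the same Neumann spectrum, then they are congruent.
\end{coro}

The main ingredient concerns the wave trace $W(t)=\sum_j\cos t\lambda_j$. A \emph{ray} is a unit speed curve in $\overline D$ which reflects specularly where it meets $\partial D$ transversally and is straight elsewhere, in particular at tangencies. A ray $\gamma$ is \emph{closed} of length $L>0$ if $\gamma(t+L)=g\gamma(t)$ for some $g\in\Gamma$ and all $t$. Let $\Lsp(\Omega)$ be the set of these lengths.

\begin{theo}\label{poisson}
For every Sinai table, in any dimension and with any horizon, and for every Robin function,
\[
\operatorname{sing\,supp}W\cap(0,\infty)=\Lsp(\Omega).
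\]
\end{theo}

Thus the Robin spectrum determines the length spectrum, and closed rays keep their lengths in an isospectral deformation. The second ingredient inverts the resulting linear conditions.

\begin{theo}\label{linear}
Let $\Omega$ be a Sinai table, with finite horizon if $n\ge3$. Let $Z$ be a smooth vector field on $\R^n$ such that $dZ$ is $\Lambda$-periodic. Suppose that
\begin{equation}\label{sums}
\sum_{j=0}^{k-1}\la Z(x_{j+1})-Z(x_j),v_j\ra=0
\end{equation}
for every ray without tangencies which closes modulo $\Lambda$ after $k\geq 1$ reflections, where $x_j$ are its reflection points and $v_j$ its outgoing velocities. Then there is a Killing field of $\R^n$ with the same normal component as $Z$ on $\partial D$.
\end{theo}

\begin{rema}
Theorem \ref{main} makes no assertion about $K_\eps$. If each $K_\eps$ is a constant, these constants are equal, since the lowest eigenvalue is strictly monotone in $K$. We do not prove Theorems \ref{main} and \ref{poisson} for the Dirichlet condition. There a ray with $k$ reflections carries the sign $(-1)^k$, and we cannot exclude cancellation.
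\end{rema}

\subsection{Schematic outline}
Section \ref{background} discusses earlier work and the origin of the method. In Section \ref{scattering}, we expand the wave trace in terms indexed by sequences of obstacles (Proposition \ref{traceformula}). Section \ref{billiards} collects what we need about dispersing billiards. In Section \ref{singularities}, we locate the singularity of each term, regroup the terms into positive quantities and prove Theorem \ref{poisson}. Section \ref{transport} converts \eqref{sums} into a transport equation and completes the proofs of Theorems \ref{linear} and \ref{main}. It uses a lemma of Liv\v{s}ic type (Lemma \ref{livsic}), whose proof is postponed to Section \ref{prooflivsic}.

\section{Background}\label{background}
Kac \cite{Kac} asked whether the spectrum determines a drum, and Gordon, Webb and Wolpert \cite{GWW} found polygons for which it does not. The weaker question of rigidity under deformations has been studied mostly near integrable tables. Guillemin and Melrose \cite{GM1} recovered a symmetric Robin function on a fixed ellipse. Hezari and Zelditch \cite{HZ1} proved infinitesimal rigidity of ellipses among domains with the same symmetries, and Vig \cite{Vig} allowed the domain and the Robin function to move together. For later results near discs and ellipses, see \cite{DKW,HZ2,Kov,FKS}.

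In the chaotic regime, the model is the theorem of Guillemin and Kazhdan \cite{GK} that closed negatively curved surfaces are spectrally rigid. Croke and Sharafutdinov \cite{CrS} extended it to all dimensions. De Simoi, Kaloshin and Wei \cite{DKW} asked for a counterpart for hyperbolic billiards. The answers known to us concern lengths of orbits. They include results for analytic open billiards with symmetries \cite{DKL}, for piecewise analytic stadia \cite{CKZ}, and, infinitesimally, for long circular stadia \cite{Shi}.

The closest work is that of Finamore and Leguil \cite{FL}. They show that a planar Sinai table with finite horizon is determined by an enriched marked length spectrum, which includes curves sliding along the obstacles. They point out that the Poisson relation does not see these curves. They ask for a trace formula which does, and note that it would give deformation rigidity of generic tables from the Dirichlet and Neumann spectra together. Theorem \ref{main} gives rigidity of all such tables from the Neumann spectrum alone, without using sliding curves.

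The passage from eigenvalues to lengths is a problem in itself. The Poisson relation \cite{AM,GM2,PS} is only the inclusion $\subset$ in Theorem \ref{poisson}. Equality is known under generic conditions, which exclude grazing rays and coincidences of lengths \cite{PS}. Such conditions cannot be imposed along an unknown deformation, and Koval and Vig \cite{KV} have shown that in convex domains rays of equal length can cancel to any finite order. For dispersing walls, it is well known that transversal rays contribute to the Neumann trace with the same sign. A grazing ray of the same length, however, is not covered by the trace formula of \cite{GM2}.

We follow \cite{Vig} in letting the Robin function vary, and our argument resembles that paper's in outline. There, the singularities of the wave trace are followed along the deformation. The Robin function enters them one order below the domain, so they give linear conditions on the boundary velocity alone, which are then inverted. For us these conditions are \eqref{sums}, and the difference in order is used in Lemma \ref{positive}. In \cite{Vig}, integrability supplies both a sequence of simple lengths and the inversion. Theorems \ref{poisson} and \ref{linear} replace these two inputs.

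Several other ideas are borrowed. Multiple reflection expansions go back to Balian and Bloch \cite{BB}, and Proposition \ref{traceformula} is a periodic Robin version of the relative trace formula of \cite{HSW}; see also \cite{FS}. The estimates on Jacobi fields come from Sinai's theory \cite{Sin,CM}. Section \ref{transport} follows the argument of \cite{GK} in the form given in \cite{PSU}, with the boundary term found in \cite{IS,IP}. The construction of a measurable coboundary in Section \ref{prooflivsic} adapts \cite{Liv,KM}. Our proof of its regularity uses the growth of normal vectors to hypersurfaces, which Chernov and Sim\'anyi \cite{ChS} exploited for another purpose.

\section{Decomposition of the wave trace}\label{scattering}
Throughout, $3d$ is the least distance between two obstacles and $\nn=-\nu$ is the outward normal of the obstacles. The Robin condition then reads $(\partial_\nn+K)u=0$. The constants $C$, $N$ and $\eta>0$ may change from line to line.

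\subsection{Resolvents}
For $J\subset I$, let $D_J=\R^n\setminus\bigcup_{i\in J}\Ob_i$, and let $d_J$ be the length metric of $\overline{D_J}$. Let $P_J$ be $-\Delta$ on $D_J$ with the Robin condition. These operators are bounded below, uniformly in $J$. We put
\[
E_J(t)=\cos t\sqrt{P_J},\qquad S_J(t)=\frac{\sin t\sqrt{P_J}}{\sqrt{P_J}},\qquad R_J(s)=(P_J+s^2)^{-1},
\]
and extend them by zero to $L^2(\R^n)$. The subscripts $0$ and $i$ stand for $J=\emptyset$ and $J=\{i\}$.

The operators $R_J$ and $sR_J$ are the Laplace transforms of $S_J$ and $E_J$. By finite speed of propagation, there is $s_0$ such that
\begin{equation}\label{L2bound}
\|1_AR_J(s)1_B\|\le Ce^{-(\Re s-s_0)d_J(A,B)},\qquad \Re s\ge s_0 .
\end{equation}
For large real $s$, the kernel $G_J$ of $R_J$ is nonnegative, as one sees by testing the equation against the negative part of a solution. It is smooth up to the boundary off the diagonal. Elliptic estimates on balls of radius $1/s$ turn \eqref{L2bound} into
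\begin{equation}\label{upper}
0\le G_J(x,y)\le s^Ne^{-(s-s_0)d_J(x,y)}
\end{equation}
when $|x-y|$ is bounded below, with the same upper bound for $|\nabla G_J|$.

From microlocal analysis we need the propagation of singularities outside a single obstacle.

\begin{theo}[\cite{Mel,Tay,MS}]\label{propagation}
Let $t>0$. The kernels of $E_i$ and $S_i$ are smooth near $(t,x,y)$, up to the boundary, unless a ray of $D_i$ of length $t$ runs from $y$ to $x$. Over $D_i\times D_i$, their wave front sets contain only covectors $(\tau,-\tau v',\tau v)$ with $\tau\ne0$, where $v$ and $v'$ are the initial and final velocities of such a ray.
\end{theo}

The same statement holds for $E_0$ and $S_0$, with straight segments.

\subsection{Multiple scattering}
Define $V_i:H^2(\R^n)\to H^{-2}(\R^n)$ by
\[
V_i=(s^2-\Delta)(R_i-R_0)(s^2-\Delta),\qquad\text{so that}\qquad R_i-R_0=R_0V_iR_0.
\]
Its norm is $O(|s|^4)$. In this section a prime denotes $d/d(s^2)$.

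\begin{lemm}\label{Vlemma}
\begin{enumerate}
\item[(a)] $V_iu$ is supported in $\Ob_i$ and depends only on the germ of $u$ along $\Ob_i$.
\item[(b)] If $u$ is $H^2$ near $\Ob_i$, then $u+R_0V_iu$ vanishes inside $\Ob_i$. Just outside $\Ob_i$, it is $H^2$ and satisfies the Robin condition.
\item[(c)] $V_i'=-V_iR_0^2V_i$.
\end{enumerate}
\end{lemm}

\begin{proof}
We have $(s^2-\Delta)R_if=f$ in $D_i$, and $R_i(s^2-\Delta)u=u$ if $u$ vanishes near $\Ob_i$. This gives (a). In (b), we may cut $u$ off and write $u=R_0f$. Then $u+R_0V_iu=R_if$. Finally, $R_i'=-R_i^2$ gives $V_i'=-\big((s^2-\Delta)R_i-1\big)\big(R_i(s^2-\Delta)-1\big)$, which is (c).
\end{proof}

Choose cutoffs $\chi_i$, permuted by $\Gamma$, equal to $1$ near $\Ob_i$ and supported in its $d$-neighborhood. Put
\[
V=\sum_iV_i,\qquad Q_0=\sum_i\chi_iR_0\chi_i,\qquad Q=\sum_{i\ne j}\chi_iR_0\chi_j .
\]
For $i\ne j$, the kernel of $\chi_iR_0\chi_j$ is smooth, and its trace norm from $H^{-2}$ to $H^2$ satisfies
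\begin{equation}\label{Qbound}
\|\chi_iR_0\chi_j\|_1\le |s|^Ne^{-\dist(\Ob_i,\Ob_j)\Re s/3}.
\end{equation}
Hence the series below converge absolutely in a region $\Re s\ge b\log(2+|\Im s|)$, with $b$ large. There,
\begin{equation}\label{series}
R_I=R_0+\sum_{k\ge0}R_0(VQ)^kVR_0 .
\end{equation}
Indeed, the right side applied to $f$ is $u=R_0f+\sum R_0\phi_i$, where $\phi_i=V_iu_i$ and $u_i=R_0f+\sum_{j\ne i}R_0\phi_j$. By Lemma \ref{Vlemma}(a), $(s^2-\Delta)u=f$ in $D$. Near $\Ob_i$ we have $u=u_i+R_0V_iu_i$, so (b) gives the boundary condition.

\begin{defi}
A \emph{word} of period $k=k(\omega)\ge1$ is a sequence $\omega=(i_j)_{j\in\Z}$ in $I$ such that $i_{j+1}\ne i_j$ and $i_{j+k}=gi_j$ for some $g=g(\omega)\in\Gamma$. The period is part of the data, and words differing by an element of $\Gamma$ are identified. With $\Gamma$ acting on functions by $gu=u\circ g^{-1}$, we put
\[
F_\omega(s)=\Tr\big(g^{-1}V_{i_k}R_0V_{i_{k-1}}R_0\cdots V_{i_1}R_0\chi_{i_0}\big).
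\]
\end{defi}

The function $F_\omega$ does not depend on the cutoffs and is unchanged when $\omega$ is shifted. It is holomorphic and polynomially bounded for $\Re s\geq s_0$. It is therefore the Laplace transform of a distribution $m_\omega(t)$.

\subsection{The trace formula}
Choose $0\le\chi\in C_0^\infty(\R^n)$ with $\sum_g\chi\circ g=1$. By the method of images,
\[
W(t)=\sum_{g\in\Gamma}\int\chi(x)E_I(t,gx,x)\,dx .
\]
Fix $L>0$. Let $L_g=\min_x|gx-x|$ and $\mathcal C=\{g\in\Gamma:L_g<L\}$. This set contains the identity and is invariant under conjugation. Write $W=W^<+W^\ge$, where $W^<$ is the sum over $g\in\mathcal C$. Let $W_0^<$ be the same sum with $E_0$ in place of $E_I$, and let $W_i=\Tr(E_i-E_0)$.

\begin{prop}\label{traceformula}
As distributions on $(0,\infty)$,
\[
W^<=W_0^<+\sum_{i\in I/\Gamma}W_i+\frac t2\sum_{g(\omega)\in\mathcal C}\frac{m_\omega}{k(\omega)} .
\]
\end{prop}

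\begin{proof}
For an operator $A$ commuting with $\Gamma$, put $\tr A=\sum_{g\in\mathcal C}\Tr(g^{-1}A\chi)$. Inserting the partition of unity gives
\[
\tr AB=\sum_{g_2g_1\in\mathcal C}\Tr(g_1^{-1}A\chi\, g_2^{-1}B\chi).
\]
Since $g_1g_2$ and $g_2g_1$ are conjugate, $\tr AB=\tr BA$. The same computation shows that $\tr$ does not depend on $\chi$. This is valid when one factor is locally of trace class and the sums converge absolutely, which \eqref{L2bound} and \eqref{Qbound} ensure below. We have $\tr(VQ)^k=\sum F_\omega$, summed over the words of period $k$ with $g(\omega)\in\mathcal C$.

Let $T_\delta$ be convolution with a radial mollifier of width $\delta$. Define $Q_{0,\delta}$ and $Q_\delta$ like $Q_0$ and $Q$, with $R_0T_\delta$ in place of $R_0$. Since $R_0'=-R_0^2$, formula \eqref{series} and cyclicity give
\begin{equation}\label{mollified}
\tr R_IT_\delta=\tr R_0T_\delta-\tr VQ_{0,\delta}'-\sum_{k\ge1}\tr(VQ)^kVQ_{0,\delta}'-\sum_{k\ge0}\tr(VQ)^kVQ_\delta' .
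\end{equation}
As $\Gamma$ acts freely on $I$, we have $-\tr VQ'_{0,\delta}=\sum_{i\in I/\Gamma}\Tr(R_i-R_0)T_\delta$.

Every term in the last two sums of \eqref{mollified} contains a smoothing factor $Q$ or $Q_\delta'$. These sums therefore converge as $\delta\to0$, with polynomial bounds in $s$ which are uniform in $\delta$. Lemma \ref{Vlemma}(c) says that $V'=VQ_0'V$. Hence $\tr(VQ)^kVQ_0'=\tr(VQ)^{k-1}V'Q$, and the two sums together contribute, in the limit,
\[
-\sum_{k\ge0}\tr(VQ)^k(VQ)'=-\frac1{2s}\frac{d}{ds}\sum_{k\ge1}\frac1k\tr(VQ)^k .
\]

Let $\phi\in C_0^\infty(0,\infty)$. Multiply \eqref{mollified} by $(2\pi i)^{-1}s\int\phi(t)e^{st}dt$ and integrate over the curve $\Re s=b\log(2+|\Im s|)$, on which this factor decreases rapidly. This replaces each $R_J$ by $\int\phi E_J\,dt$, which is locally of trace class, so we may let $\delta\to0$ in the remaining terms too. Since $-d/ds$ corresponds to multiplication by $t$, the formula follows.
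\end{proof}

\section{Billiards}\label{billiards}
\subsection{Minimal polygons}
A \emph{polygon} for the word $\omega$ is a sequence of points $x_j\in\Ob_{i_j}$ with $x_{j+k}=gx_j$. Its links are allowed to cross obstacles. Its length is $\sum_{j=1}^k|x_j-x_{j-1}|$, and $L_\omega$ denotes the least such length. Let $v_j$ be the unit vector from $x_j$ to $x_{j+1}$. We call $j$ a \emph{bend} if $x_j\in\partial\Ob_{i_j}$ and $v_j-v_{j-1}$ is a positive multiple of $\nn(x_j)$. A bend is thus a transversal specular reflection.

\begin{lemm}\label{polygons}
\begin{enumerate}
\item[(a)] A polygon is minimal if and only if every $j$ with $v_j\ne v_{j-1}$ is a bend.
\item[(b)] All minimal polygons for $\omega$ have the same bends, at the same points.
\item[(c)] $L_{g(\omega)}\le L_\omega$, with equality if and only if there is no bend.
\item[(d)] Only finitely many words, and finitely many conjugacy classes in $\Gamma$, have $L_\omega$, respectively $L_g$, below a given bound.
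\end{enumerate}
\end{lemm}

\begin{proof}
The length is a smooth convex function on the convex set $\prod_{j=1}^k\Ob_{i_j}$, with gradient $v_{j-1}-v_j$ in $x_j$. So (a) is the first order condition for a minimum.

The average of two minimal polygons is minimal. Equality in the triangle inequality then shows that they have the same $v_j$. At a bend, $x_j$ is determined by its normal. This proves (b).

If there is no bend, $g$ translates a line by $L_\omega$, and so $L_g=L_\omega$. If there is a bend, the midpoint $x$ of a link has $|gx-x|<L_\omega$. This proves (c). Part (d) holds because $\R^n/\Gamma$ is compact and every link has length at least $3d$.
\end{proof}

A closed ray is either a line, of length $L_g$, or a minimal polygon for the word of its transversal reflections. In particular $\Lsp(\Omega)$ is discrete.

\subsection{The billiard map}\label{map}
This subsection is used only in Sections \ref{transport} and \ref{prooflivsic}. In it and in those sections, we work modulo $\Lambda$ and assume finite horizon if $n\ge3$.

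Let $M$ be the disjoint union, over $i\in I/\Lambda$, of the sets of oriented lines which meet the interior of $\Ob_i$. It is the interior of a compact manifold with smooth boundary. A point $y\in M$ stands for the ray which leaves $\Ob_i$ along $y$. This ray meets another obstacle, by recurrence of linear flows on a torus. The segment up to that point is the \emph{chord} of $y$. If the meeting is transversal, $\beta(y)\in M$ denotes the reflected line. For $k\in\Z$, let $M_k$ be the open set on which $\beta^k$ is defined.

Let $e(y)$ be the point at which $y$ leaves the $d$-neighborhood of $\Ob_i$. It lies on the chord, and it is a smooth function on $\overline M$. A vector $w\in T_yM$ defines a variation of rays. Its component $\mathcal J(t)$ normal to the ray is affine on each chord, and $\mathcal J'=d\mathcal J/dt$ is the variation of the velocity. Evaluating at $e(y)$, we put
\[
|w|^2=|\mathcal J|^2+|\mathcal J'|^2,\qquad q(w)=\la \mathcal J,\mathcal J'\ra .
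\]
These are a smooth metric and a smooth quadratic form on $\overline M$. The map $\beta$ preserves the symplectic form $\la \mathcal J_1,\mathcal J_2'\ra-\la \mathcal J_1',\mathcal J_2\ra$ and its volume $\mu$.

At a reflection we have $v^+-v^-=2c\,\nn$, where $c=\la v^+,\nn\ra>0$. If $\xi$ is the variation of the reflection point, then $\mathcal J^\pm$ is the projection of $\xi$ to $(v^\pm)^\perp$. Differentiating the reflection law and pairing with $\xi$, we find
\begin{equation}\label{jump}
c|\xi|\le|\mathcal J^+|=|\mathcal J^-|\le|\xi|,\qquad \la \mathcal J,\mathcal J'\ra^+-\la \mathcal J,\mathcal J'\ra^-=2c\la d\nn(\xi),\xi\ra .
\end{equation}
When $n=2$, the first inequality is an equality.

\begin{lemm}\label{hyperbolic}
There are $k_0\geq 1$ and $c_0,\theta\in(0,1)$ with the following property. Let $y\in M_k$ with $k\ge k_0$, let $w_0\in T_yM$ and put $w_j=d\beta^jw_0$. Then $q(w_j)$ is nondecreasing in $j$, and
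\begin{gather}
q(w_{k_0})-q(w_0)\ge c_0\sum_{j=1}^{k_0}|w_j|^2,\label{H1}\\
|w_j|\le C\big(\theta^j|w_0|+\theta^{k-j}|w_k|\big),\qquad 0\le j\le k.\label{H2}
\end{gather}
\end{lemm}

\begin{proof}
By \eqref{jump}, the increment of $\la\mathcal J,\mathcal J'\ra$ along a ray is $\int|\mathcal J'|^2dt+\sum2c\la d\nn(\xi),\xi\ra$, which is nonnegative. In \eqref{H1}, the integral covers a length at least $d$ of each of the chords $1,\dots,k_0$. So it controls $|\mathcal J'|^2$ on them.

If $n=2$, take $k_0=1$. The sum controls $|\mathcal J|^2$ at the reflection, since $c|\xi|^2\ge|\mathcal J|^2$. If $n\ge3$, there are $k_0$ and $c_1>0$ such that one of any $k_0$ consecutive reflections has $c\ge c_1$. Otherwise, a limit of long and nearly straight rays would be a line avoiding the interiors of all obstacles. The sum then controls $|\mathcal J|^2$ at that reflection.

In both cases, the time from the first reflection to $e(\beta^{k_0}y)$ is bounded and $|\mathcal J|$ is continuous. This proves \eqref{H1}.

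Put $q_j=q(w_j)$. By \eqref{H1}, $q_j-q_{j-k_0}\ge c_0|q_j|$. We iterate this forwards if $q_j\ge0$ and backwards if $q_j<0$. This gives $|q_j|\le C(\theta^{2j}|w_0|^2+\theta^{2(k-j)}|w_k|^2)$. Now \eqref{H1}, applied to a block containing $j$, gives \eqref{H2}.
\end{proof}

The \emph{characteristic direction} of a hypersurface in $M$ is the symplectic orthogonal of its tangent space.

\begin{lemm}\label{singular}
The complement of $\bigcap_{k>0}M_k$ lies in countably many smooth hypersurfaces on whose characteristic directions $q<0$. The same holds for $\bigcap_{k<0}M_k$, with $q>0$.
\end{lemm}

\begin{proof}
The lines tangent to an obstacle form a hypersurface. Its tangent space is given by $\la \mathcal J,\nn\ra=0$ at the point of tangency. Its characteristic direction is therefore $\mathcal J=0$, $\mathcal J'=\nn$ at that point. For this field, $\la \mathcal J,\mathcal J'\ra$ is negative before the tangency and positive after it. Now carry the hypersurface through the preceding or following transversal reflections. These are symplectic, and $\la\mathcal J,\mathcal J'\ra$ is monotone along the ray.
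\end{proof}

\section{Positivity and the singularities of the wave trace}\label{singularities}
We keep $L>0$ fixed. A function of the real variable $s\to\infty$ is called \emph{negligible} if it is $O(e^{-(L+\eta)s})$ for some $\eta>0$.

\subsection{The individual terms}
\begin{lemm}\label{easy}
The distributions $W_0^<$ and $W_i$ are smooth near $t=L$.
\end{lemm}

\begin{proof}
The integral $\int\chi E_0(t,gx,x)\,dx$ can be singular at $t>0$ only if $t$ is a critical value of $|gx-x|$. This function is convex, so $t=L_g<L$.

A ray in $D_i$ returns to its starting point $x$ only by a normal reflection, at time $2\dist(x,\Ob_i)$. By Theorem \ref{propagation}, $E_i(t,x,x)$ is thus smooth for $t$ near $L$ and $x$ in a thin collar of $\partial\Ob_i$. Elsewhere, its singular covectors have $x$-component $2\tau v\ne0$, so they disappear on integration in $x$. Finally, $E_0(t,x,x)$ is smooth for $t>0$, and it equals $E_i(t,x,x)$ for distant $x$.
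\end{proof}

\begin{lemm}\label{causal}
For every $\eta>0$, we have $|F_\omega(s)|\le C|s|^Ne^{-(L_\omega-\eta)\Re s}$ when $\Re s\geq s_0$. The distribution $m_\omega$ vanishes for $t<L_\omega$ and is smooth for $t>L_\omega$.
\end{lemm}

\begin{proof}
Insert a fine partition of unity on both sides of each $V_{i_j}$. By \eqref{L2bound}, each factor $V_{i_j}$ or $R_0$ is then bounded by a power of $|s|$ times $e^{-\rho\Re s}$, where $\rho$ is the distance between the two adjacent cutoffs. For $R_0$, this holds in trace norm. The distances add up to at least $L_\omega-\eta$. This proves the bound, and the support follows from the Paley--Wiener theorem.

Now shrink the $\chi_i$ into the $\eta$-neighborhoods of the obstacles. Let $C_i=[-\Delta,\chi_i]$. Choose $\psi_i\in C_0^\infty(D_i)$, supported in the same neighborhood, with $\psi_iC_i=C_i$. If $(s^2-\Delta)u=0$ near $\supp\chi_i$, then $\chi_iu=R_0C_iu$, and so $V_iu=V_iR_0\psi_iC_iu$. We substitute this for each $V_{i_j}$ and permute cyclically. The result is
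\[
F_\omega=\Tr(g^{-1}A_{k-1}\cdots A_0),\qquad A_j=C_{i_{j+1}}(R_{i_j}-R_0)\psi_{i_j}.
\]
Let $a_j(t,x,y)$ be the kernel of $C_{i_{j+1}}(S_{i_j}(t)-S_0(t))\psi_{i_j}$ for $t>0$. It vanishes for $t<d$. Then $m_\omega$ is the pushforward of
\[
\prod_{j=0}^{k-1}a_j(t_j,x_{j+1},x_j),\qquad x_k=gx_0,
\]
under the map $t=\sum t_j$, which is proper on the support.

We apply Theorem \ref{propagation} and the calculus of wave front sets \cite[\S8.2]{Hor}. The product is defined, because each singular covector of $a_j$ has $\tau_j\ne0$. If $(t,\tau)$ is in the wave front set of $m_\omega$, then every $\tau_j$ equals $\tau$, so that every factor is singular, and the covectors at each $x_j$ cancel. We obtain a closed broken line of length $t$ which passes straight through points $x_j$ within $\eta$ of $\Ob_{i_j}$. Between $x_j$ and $x_{j+1}$, it is straight or reflects once on $\Ob_{i_j}$. In the latter case, we move $x_j$ forward to the reflection point.

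As $\eta\to0$, a subsequence converges to a polygon of length $t$ which satisfies the condition in Lemma \ref{polygons}(a). Hence $t=L_\omega$.
\end{proof}

Let $\mathcal W$ be the finite set of words with $L_\omega=L$ and at least one bend. On $t>0$, define
\begin{equation}\label{H}
H=\frac2tW^\ge+\sum_{\omega\in\mathcal W}\frac{m_\omega}{k(\omega)} .
\end{equation}
Proposition \ref{traceformula} and Lemmas \ref{polygons}, \ref{easy} and \ref{causal} give
\begin{equation}\label{reduction}
\supp H\subset[L,\infty),\qquad W-\tfrac t2H\ \text{ is smooth near } L.
\end{equation}
Because $H$ vanishes before $L$, its singularity can be detected by its Laplace transform at real $s$. We now estimate that transform.

\subsection{Summing over the obstacles met by a link}
The functions $F_\omega$ do not have a common sign, since the letters which are not bends create shadows. We therefore sum over those letters.

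A \emph{skeleton} is a word $\sigma=(j_l)\in\mathcal W$ in which every index is a bend. It has a unique minimal polygon $(z_l)$. Let $J_l$ be the set of $i\ne j_l$ such that $\Ob_i$ meets the link $[z_{l-1},z_l]$. Note that $j_{l-1}\in J_l$. For $y\in\partial\Ob_{j_l}$ and $y'\in\partial\Ob_{j_{l-1}}$, put
\[
b_l(y,y')=(\partial_{\nn(y)}+K(y))\,G_{J_l}(y,y').
\]
With $m=k(\sigma)$ and $y_m=g(\sigma)y_0$, we define an integral over $\prod_{l<m}\partial\Ob_{j_l}$ by
\[
\Phi_\sigma(s)=\int\prod_{l=1}^mb_l(y_l,y_{l-1})\,dy_0\cdots dy_{m-1}.
\]

\begin{lemm}\label{resum}
The difference $\sum_{\omega\in\mathcal W}F_\omega/k(\omega)-\sum_\sigma\Phi_\sigma/k(\sigma)$ is negligible.
\end{lemm}

\begin{proof}
By shift invariance, we may restrict the first sum to words with a bend at $0$, if we replace $k(\omega)$ by the number of bends in a period. Deleting the other letters from such a word leaves a skeleton $\sigma$, by Lemma \ref{polygons}(a). Its consecutive letters are distinct, since a segment leaving a convex body does not return to it. The deleted letters between $j_{l-1}$ and $j_l$ belong to $J_l$.

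Conversely, consider all words obtained from $\sigma$ by inserting, for $1\le l\le m$, a string of letters from $J_l$ between $j_{l-1}$ and $j_l$. Each has $L_\omega\ge L$. If $L_\omega=L$, the inserted vertices of a minimal polygon lie in order on the links of $(z_l)$, so the bends are exactly the letters of $\sigma$.

The insertions with $L_\omega>L$ have a negligible sum. Indeed, \eqref{Qbound} bounds the total contribution of period $k$ by $(s^Ne^{-ds})^k$, and Lemma \ref{causal} applies to the finitely many words of small period. It remains to show that the sum over all insertions is $\Phi_\sigma$.

Let $j=j_{l-1}$, and let $(s^2-\Delta)u=0$ near $\Ob_j$. Put
\[
h=\sum R_0V_{i_p}\cdots R_0V_{i_1}R_0V_ju,
\]
summed over $p\ge0$ and over strings in $J_l$ such that $j,i_1,\dots,i_p$ has distinct consecutive letters. Then $(s^2-\Delta)h=0$ in $D_{J_l}$. As in the proof of \eqref{series}, $u+h$ satisfies the Robin condition on $\partial\Ob_j$, and $h$ satisfies it on the other obstacles of $J_l$. Green's formula gives
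\[
h(x)=\int_{\partial\Ob_j}G_{J_l}(x,y')\,(\partial_\nn+K)u(y')\,dy'.
\]
Thus $(\partial_\nn+K)h$ on $\partial\Ob_{j_l}$ is obtained from $(\partial_\nn+K)u$ on $\partial\Ob_{j_{l-1}}$ by the smooth kernel $b_l$. By cyclicity, the sum over all insertions is the trace of $g^{-1}$ times the product of these $m$ integral operators. This trace is $\Phi_\sigma$.
\end{proof}

\subsection{Lower bounds}
Grazing an obstacle reduces the Green's function by at most a power of $s$.

\begin{lemm}\label{lower}
Let $x\in D_J$, and let $[x,y]$ be a segment in $\overline{D_J}$ with $y\ne x$. If $y\in\partial D_J$, assume that the segment is transversal there. Then, for large $s$,
\[
G_J(x',y')\ge s^{-N}e^{-s|x-y|}
\]
for all $x',y'\in\overline{D_J}$ within $1/s$ of $x$ and $y$ respectively.
\end{lemm}

\begin{proof}
Let $y_*=y$ if $y\in D_J$. Otherwise let $y_*=y+a\nn/s$, with a large constant $a$. By Harnack's inequality at scale $1/s$, which holds up to the boundary under the Robin condition, it is enough to bound $G_J(x,y_*)$. By the maximum principle, this is at least the Dirichlet Green's function
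\[
\int_0^\infty(4\pi t)^{-n/2}e^{-s^2t-|x-y_*|^2/4t}\,p(t)\,dt .
\]
Here $p(t)$ is the probability that the path $y_*+r(x-y_*)+\sqrt{2t}\,B_r$, $0\le r\le1$, stays in $D_J$, where $B$ is a standard Brownian bridge. On the interval $0\le t-|x-y|/2s\le s^{-2}$, the exponent is $-s|x-y|+O(1)$. So it suffices to bound $p(t)$ below on this interval.

The open segment is tangent to finitely many obstacles, at distinct parameters $r_i\in(0,1)$, with normals $\nn_i$. Consider the event that $\sup|B|\le C$ and that $\la B_r,\nn_i\ra\ge1$ on a small fixed interval around each $r_i$. For large $C$, it has probability $p_0>0$. On this event, for large $s$, the path avoids every obstacle which does not contain $y$. This is because each tangent obstacle lies behind its tangent plane and $\sqrt{2t}\gg a/s$.

If $y\in\partial D_J$, the path meets the tangent plane at $y$ with probability $\exp(-a\la x-y,\nn\ra/st)$, by the reflection principle. For large $a$, this is less than $p_0/2$. Hence $p(t)\ge p_0/2$.
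\end{proof}

The next lemma uses that $K$ has lower order than $\partial_\nn$.

\begin{lemm}\label{positive}
For every skeleton, $\Phi_\sigma$ is nonnegative up to a negligible function. If its polygon $(z_l)$ lies in $\overline D$, then $\Phi_\sigma\ge s^{-N}e^{-sL}$ for large $s$. If it does not, $\Phi_\sigma$ is negligible.
\end{lemm}

\begin{proof}
By \eqref{upper}, $|b_l|\le s^Ne^{-sd_{J_l}}$. Since $(z_l)$ is the unique minimal polygon, we may restrict the integral to any fixed neighborhood of it, with a negligible error. If a link meets the interior of an obstacle, then $\sum d_{J_l}(z_l,z_{l-1})>L$, and $\Phi_\sigma$ is negligible.

Let $(y,y')$ be close to $(z_l,z_{l-1})$. Since $l$ is a bend, $\la\nn(y),y'-y\ra\ge2c_2|y'-y|$ for some fixed $c_2>0$. The function $h=G_{J_l}(\cdot,y')$ is a nonnegative solution of $(s^2-\Delta)h=0$ near the ball of radius $d$ about $y$, because $j_l\notin J_l$. Its spherical harmonics of degrees $0$ and $1$ give the mean value formulas
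\[
h(y)=\alpha_0\int_{S^{n-1}}h(y+d\zeta)\,dS(\zeta),\qquad \partial_\nn h(y)=\alpha_1\int_{S^{n-1}}\la\nn,\zeta\ra h(y+d\zeta)\,dS(\zeta).
\]
Testing them on $e^{s\la\nn,x\ra}$ shows that $0<s\alpha_0\le\alpha_1\le s^Ne^{-sd}$. Therefore
\[
b_l(y,y')-h(y)=\int_{S^{n-1}}\big(\alpha_1\la\nn,\zeta\ra+(K(y)-1)\alpha_0\big)h(y+d\zeta)\,dS(\zeta).
\]
Where $\la\nn,\zeta\ra\ge c_2$, the integrand is nonnegative for large $s$. Elsewhere, $\zeta$ stays away from the direction of $y'-y$, so that $d+|y+d\zeta-y'|\ge|y-y'|+\eta$. By \eqref{upper},
\begin{equation}\label{bpositive}
b_l(y,y')\ge G_{J_l}(y,y')-s^Ne^{-s(|y-y'|+\eta)} .
\end{equation}

Since $\sum|y_l-y_{l-1}|\ge L$, we may now replace each $b_l$ by its positive part, with a negligible error. If the polygon lies in $\overline D$, we restrict the resulting integral to $|y_l-z_l|\le1/s$ and apply \eqref{bpositive} and Lemma \ref{lower}.
\end{proof}

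\subsection{Proof of Theorem \ref{poisson}}
The Laplace transform of the first term of \eqref{H} is
\[
\Phi_0(s)=2\int_s^\infty r\sum_{L_g\ge L}\int\chi(x)\,G_I(r;gx,x)\,dx\,dr\ \ge0,
\]
where $G_I(r;\cdot,\cdot)$ is the kernel of $R_I(r)$. By Lemma \ref{resum}, the Laplace transform $\widehat H$ of $H$ equals $\Phi_0+\sum_\sigma\Phi_\sigma/k(\sigma)$, up to a negligible function.

Suppose that there is a closed ray of length $L$. If it has a transversal reflection, it is the polygon of a skeleton, and $\Phi_\sigma\ge s^{-N}e^{-sL}$. If not, it is a line translated by some $g$ with $L_g=L$. Choose a point $x\in D$ on it. After moving the line by $\Gamma$, we may assume that $\chi(x)>0$. Lemma \ref{lower}, applied to $[gx,x]$, then gives $\Phi_0\ge s^{-N}e^{-sL}$. In either case, all other terms are nonnegative up to negligible functions, and so
\[
\widehat H(s)\ge s^{-N}e^{-sL}.
\]
If $W$ were smooth near $L$, then by \eqref{reduction} $H$ would be smooth near $L$ and would vanish to infinite order there. This would give $\widehat H(s)=O(s^{-\infty}e^{-sL})$, a contradiction.

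Now suppose that $L\notin\Lsp(\Omega)$. Then every $\Phi_\sigma$ is negligible. Moreover, $d_I(gx,x)>L$ whenever $L_g\ge L$, since otherwise the segments $g^j[x,gx]$ would form a line in $\overline D$. By compactness and \eqref{upper}, $\Phi_0$ is negligible, and hence so is $\widehat H$. Apply the Phragm\'en--Lindel\"of theorem to $e^{(L+\eta)s}\widehat H(s)$ in the upper and lower halves of a right half-plane. It shows that this function is polynomially bounded. So $H$ vanishes near $L$, and $W$ is smooth there. \qed

\section{Converting the periodic sums into a transport equation}\label{transport}
\subsection{The transport equation}
We use the notation of Section \ref{map} and the following lemma, which is proved in Section \ref{prooflivsic}.

\begin{lemm}\label{livsic}
Let $f\in C^\infty(M_1)$ be real, with
\begin{equation}\label{df}
|df(w)|\le C(|w|+|d\beta\,w|).
\end{equation}
If the sum of $f$ over every periodic orbit of $\beta$ is zero, then $f=u\circ\beta-u$ for a bounded, locally Lipschitz function $u$ on $M$ with bounded gradient.
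\end{lemm}

Let $Z$ be as in Theorem \ref{linear}. For $y\in M_1$, follow the ray in $\R^n$ from $e_0=e(y)$, with velocity $v_0$, to the reflection point $x_1$, and then with velocity $v_1$ to $e_1=e(\beta y)$. Put
\[
f(y)=\la Z(x_1)-Z(e_0),v_0\ra+\la Z(e_1)-Z(x_1),v_1\ra .
\]
This is well defined because $dZ$ is periodic. Its periodic sums are those in \eqref{sums}.

To check \eqref{df}, note that the variations of $e_0$, $e_1$ and $v_1$ contribute $O(|w|+|d\beta\,w|)$. The variation $\xi$ of $x_1$ contributes $\la dZ(\xi),v_0-v_1\ra=O(c|\xi|)$, which is $O(|\mathcal J(x_1)|)$ by \eqref{jump}. The variation of $v_0$ contributes at most $C|x_1-e_0||\mathcal J'|=C|\mathcal J(x_1)-\mathcal J(e_0)|$. Since $|\mathcal J(x_1)|\le C|d\beta\,w|$, Lemma \ref{livsic} applies.

\begin{lemm}\label{Ulemma}
There is a bounded function $U$ on $(D/\Lambda)\times S^{n-1}$, with bounded weak gradient in $x$, such that
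\begin{equation}\label{XU}
v\cdot\nabla_xU=-\la dZ(v),v\ra .
\end{equation}
For $x\in\partial D$, the function $U(x,\cdot)$ is even under reflection in $T_x\partial D$.
\end{lemm}

\begin{proof}
If the backward ray from $(x,v)$ first meets $\partial D$ transversally, then $(x,v)$ lies on the chord of some $y\in M$. In that case put
\[
U(x,v)=\la Z(e(y))-Z(x),v\ra-u(y).
\]
If the forward ray first meets $\partial D$ transversally, at $x_1$, with reflected line $y_1$ and velocity $v_1$, put
\[
U(x,v)=\la Z(x_1)-Z(x),v\ra+\la Z(e(y_1))-Z(x_1),v_1\ra-u(y_1).
\]
The two definitions agree where both apply, since $f=u\circ\beta-u$. They are locally Lipschitz, and they give \eqref{XU} and the boundary condition. A unit translation of a line has $|w|\le1$, so the first formula gives $|\nabla_xU|\le C$ almost everywhere.

For almost every $v$, the linear flow on $\R^n/\Lambda$ is minimal. Then $U(\cdot,v)$ is defined except on lines tangent to two obstacles. The corresponding two hypersurfaces of tangent lines have different characteristic directions, by the proof of Lemma \ref{singular}. So they meet in codimension two. By Sard's theorem, for almost every $v$, the exceptional points $x$ lie in countably many submanifolds of codimension two. Almost every line parallel to a coordinate axis misses this set. Hence $U(\cdot,v)$ is Lipschitz on $D/\Lambda$, uniformly in $v$. It is bounded because it equals $-u(y)$ at $e(y)$.
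\end{proof}

\subsection{An energy inequality}
Consider functions of $v\in\R^n$ which are square integrable for the standard Gaussian measure. Let $\mathcal H_k$ be the span of the Hermite polynomials of degree $k$. The operators $a_i=\partial_{v_i}$ and $a_i^*=v_i-\partial_{v_i}$ lower and raise the degree by one, and $[a_i,a_j^*]=\delta_{ij}$. Writing $\partial_i=\partial_{x_i}$, we have
\[
v\cdot\nabla_x=X_++X_-,\qquad X_+=\sum a_i^*\partial_i,\qquad X_-=\sum a_i\partial_i .
\]

\begin{lemm}\label{energy}
Let $F\in H^1(D/\Lambda;\mathcal H_k)$ be real, and even under reflection at each boundary point. Then
\[
\|X_+F\|^2\ge\|X_-F\|^2+\|\nabla_xF\|^2 .
\]
\end{lemm}

\begin{proof}
The boundary condition says that $F$ takes values in a smooth subbundle over $\partial D$. By density, we may therefore assume that $F$ is smooth. The commutation relations give
\[
|X_+F|^2-|X_-F|^2-|\nabla_xF|^2=\sum_{i,j}\partial_j\big(\la a_iF,a_j\partial_iF\ra-\la a_jF,a_i\partial_iF\ra\big).
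\]
We integrate by the divergence theorem. At a boundary point, take the last coordinate axis along $\nn$ and the others along principal directions, with curvatures $\kappa_\alpha>0$. The boundary integrand is
\[
-\sum_{\alpha<n}\la A_\alpha F,\partial_\alpha F\ra,\qquad A_\alpha=a_n^*a_\alpha-a_\alpha^*a_n=v_n\partial_{v_\alpha}-v_\alpha\partial_{v_n}.
\]
As $x$ moves in the direction $\alpha$, the normal turns towards that direction at rate $\kappa_\alpha$. Differentiating the boundary condition thus shows that $\partial_\alpha F+\kappa_\alpha A_\alpha F$ is even in $v_n$. Since $A_\alpha F$ is odd in $v_n$, the integrand equals $\sum\kappa_\alpha|A_\alpha F|^2\ge0$.
\end{proof}

\subsection{Proof of Theorem \ref{linear}}
Extend $U$ to be positively homogeneous of degree one in $v$. Equation \eqref{XU} and the boundary condition remain true. Expand $U=\sum U_k$, with $U_k$ taking values in $\mathcal H_k$. Each $U_k$ satisfies the boundary condition, and $\sum\|\nabla_xU_k\|^2<\infty$.

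The right side of \eqref{XU} is a polynomial of degree two in $v$. Hence $X_+U_k+X_-U_{k+2}=0$ for $k\ge2$, and Lemma \ref{energy} gives
\[
\|X_-U_{k+2}\|^2\ge\|X_-U_k\|^2+\|\nabla_xU_k\|^2,\qquad k\ge2.
\]
On the other hand, $\|X_-U_k\|^2\le(k+n)\|\nabla_xU_k\|^2$, because $\sum a_ia_i^*=k-1+n$ on $\mathcal H_{k-1}$. It follows that
\[
\|\nabla_xU_{k+2j}\|^2\ge\frac{\|\nabla_xU_k\|^2}{k+2j+n},\qquad j\ge1 .
\]
The left side is summable in $j$, so $\nabla_xU_k=0$ for all $k\ge2$.

Write $U_1=\la Y(x),v\ra$. The even part of \eqref{XU} now says that $\la d(Z+Y)(v),v\ra=0$ for all $v$. Since $D$ is connected, $Z+Y$ is a Killing field. The boundary condition says that $Y$ is tangent to $\partial D$. \qed

\subsection{Proof of Theorem \ref{main}}
By Theorem \ref{poisson}, $\Lsp(\Omega_\eps)$ is a fixed discrete set. Fix $\eps$ and let $Z=(\partial_\eps\varphi_\eps)\circ\varphi_\eps^{-1}$. By Bieberbach's theorem, conjugation by $\varphi_\eps$ takes translations to translations. So $dZ$ is periodic.

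A closed ray as in Theorem \ref{linear} is a critical point of the length on a product of obstacle boundaries. The Hessian is $\int|\mathcal J'|^2dt+\sum2c\la d\nn(\xi),\xi\ra$, which is positive definite. The ray therefore persists for nearby parameters. Its length is a $C^1$ function of the parameter, with derivative equal to the sum in \eqref{sums}. This length takes values in a discrete set, so the sum vanishes.

Theorem \ref{linear} gives a Killing field $X_\eps$ whose normal component is the normal velocity of $\partial D_\eps$. Choose finitely many obstacles whose centroids affinely span $\R^n$. A Killing field tangent to their boundaries vanishes at the centroids, and hence is zero. So $X_\eps$ is unique and depends continuously on $\eps$.

Let $h_\eps$ be the flow of the time dependent field $X_\eps$, with $h_0=\mathrm{Id}$. The obstacles of $h_\eps^{-1}(D_\eps)$ have normal velocity zero, so their support functions do not depend on $\eps$. Thus $D_\eps=h_\eps(D_0)$. Finally, for $g\in\Gamma_0$, the isometry $h_\eps^{-1}\varphi_\eps g\varphi_\eps^{-1}h_\eps$ moves continuously in the symmetry group of $D_0$, which is discrete. It therefore equals $g$. \qed

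\section{Proof of Lemma \ref{livsic}}\label{prooflivsic}
The discontinuities of the iterates of $\beta$ are dense, so nearly closed orbits cannot always be closed up. We first construct $u$ on orbits which approach grazing slowly. We then show that $e^{iu}$ has bounded variation, and that hyperbolicity forces the singular part of its derivative to vanish.

\subsection{Notation}
Let $\ell(y)$ be the least of the following numbers: $1$, $d$, $\dist(y,\partial M)$, and the distance from the chord of $y$ to the obstacles other than the two at its ends. By Lemma \ref{singular}, all iterates of almost every $y$ are defined. For such $y$, put
\[
r(y)=\inf_{k\in\Z}\theta^{-|k|}\ell(\beta^ky).
\]

\begin{lemm}\label{measure}
We have $\mu\{r\le\delta\}\le C\delta$.
\end{lemm}

\begin{proof}
Since $\mu$ is invariant and $\sum\theta^{|k|}<\infty$, it suffices to prove this for $\ell$ and for small $\delta$. The $\delta$-neighborhood of $\partial M$ has measure $O(\delta)$.

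Suppose that a chord passes within $\delta$ of a third obstacle, and let $\rho$ be the distance to $\partial D$. Near its closest approach, the chord spends time at least $\sqrt\delta$ in the set
\[
\{(x,v):\rho(x)\le C\delta,\ |\la v,\nabla\rho(x)\ra|\le C\sqrt\delta\}.
\]
This set has Liouville measure $O(\delta^{3/2})$. Since the Liouville measure is $d\mu\,dt$, such chords have measure $O(\delta)$.
\end{proof}

By Poincar\'e recurrence, there is an invariant set $M_*$ of full measure on which $r>0$ and every point $y$ has \emph{return times} $k\to\infty$, along which $\beta^ky\to y$ and $r(\beta^ky)\to r(y)$. We write $f_k=\sum_{j=0}^{k-1}f\circ\beta^j$.

\subsection{Closing chains of orbits}
\begin{lemm}\label{closing}
There are constants $A$ and $C_1$ such that, for all $m\ge1$ and $r_*>0$, there is $k_*$ with the following property. Let $y_a\in M_*$ and $k_a\ge k_*$, for $a\in\Z/m\Z$. Put
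\[
y_a^-=\beta^{k_{a-1}}y_{a-1},\qquad\delta_a=\dist(y_a^-,y_a),\qquad r_a=\min\big(r(y_a^-),r(y_a)\big).
\]
If $r_a\ge\max(A\delta_a,r_*)$ for all $a$, then $\big|\sum_af_{k_a}(y_a)\big|\le C_1\sum_a\delta_a$.
\end{lemm}

\begin{proof}
Since $\delta_a\le1/A$, for large $A$ the points $y_a^-$ and $y_a$ lie well inside one chart of a fixed finite atlas. In these charts we solve
\begin{equation}\label{homotopy}
y_a(t)-\beta^{k_{a-1}}y_{a-1}(t)=(1-t)(y_a-y_a^-),\qquad y_a(0)=y_a,
\end{equation}
for $0\le t\le1$, by continuation in $t$.

Consider the linearization at a solution. Let $w_a$ be tangent vectors at $y_a(t)$. Put $w_a^-=d\beta^{k_{a-1}}w_{a-1}$, $p_a=w_a-w_a^-$ and $w_*=\max_a(|w_a|+|w_a^-|)$. By \eqref{H2}, $q$ is $O(\theta^{k_*}w_*^2)$ in the middle of each orbit segment. By \eqref{H1}, the monotonicity of $q$ and the smoothness of $q$ on $\overline M$,
\begin{align*}
c_0|w_a^-|^2&\le q(w_a^-)-q(w_a)+C\theta^{k_*}w_*^2\\
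&\le C\delta_a|w_a^-|^2+C|p_a|\big(|w_a^-|+|p_a|\big)+C\theta^{k_*}w_*^2 .
\end{align*}
For large $A$ and $k_*$, this gives first $w_*\le C\max_b|p_b|$, and then
\[
|w_a|+|w_a^-|\le C|p_a|+C\theta^{k_*/2}\max_b|p_b|.
\]
Here $C$ is independent of $A$, $m$ and $k_*$. In particular, the linearization is invertible, so a solution can be continued locally.

Put $\epsilon_a=\delta_a+\theta^{k_*/2}\max_b\delta_b$, and take $k_*$ so large that $\theta^{k_*/2}\le\min(r_*,1/m)$. Then $\epsilon_a\le2r_a/A$ and $\sum\epsilon_a\le2\sum\delta_a$. Differentiating \eqref{homotopy} and using \eqref{H2}, we obtain
\begin{equation}\label{speed}
\Big|\frac d{dt}\beta^jy_a(t)\Big|\le C\big(\theta^j\epsilon_a+\theta^{k_a-j}\epsilon_{a+1}\big)\le\frac CA\,\ell(\beta^jy_a),\qquad0\le j\le k_a .
\end{equation}
For $j<k_a$, the same bound holds for $|\mathcal J|$ along the $j$th chord, since $|\mathcal J|$ is largest at an end. If the distance from this chord to a third obstacle is at most $d$, it is attained at an interior point of the chord. It then changes at a rate at most $\max|\mathcal J|$.

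For large $A$, all distances to $\partial M$ and to third obstacles therefore stay above $\frac12\ell(\beta^jy_a)$. So no tangency appears, and the solution continues to $t=1$. There it is a periodic orbit, on which the sum of $f$ is zero. By \eqref{df} and \eqref{speed}, this sum has changed by at most $C\sum\epsilon_a$ since $t=0$.
\end{proof}

\subsection{A measurable solution}
Call $y,y'\in M_*$ \emph{close} if $A\dist(y,y')<\min(r(y),r(y'))$. Form a directed graph on $M_*$ with three kinds of edges:
\begin{itemize}
\item $y\to\beta y$, of weight $f(y)$;
\item $\beta y\to y$, of weight $-f(y)$;
\item $y\to y'$ for close points, of weight $C_1\dist(y,y')$.
\end{itemize}

We claim that every cycle has nonnegative weight. Lemma \ref{closing} with $m=1$ shows that $f_k(y)\to0$ along the return times of $y$. Replace each edge of the cycle by a long forward orbit from its initial point. For the three kinds of edges, we take orbits of lengths $k+1$, $k-1$ and $k$, where $k$ is a return time of $\beta y$, $y$ and $y$ respectively. The sums of $f$ over these orbits tend to $f(y)$, $-f(y)$ and $0$. The gaps at their ends tend to $0$, $0$ and $\dist(y,y')$. Lemma \ref{closing} applies for large return times, and in the limit it gives the claim.

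Choose a base point in each component of the graph. Let $u(y)$ be the infimum of the weights of the paths from the base point to $y$. It is finite, since there is a path back and cycles have nonnegative weight. By construction,
\begin{equation}\label{u}
u\circ\beta-u=f\ \text{ on }M_*,\qquad|u(y)-u(y')|\le C_1\dist(y,y')\ \text{ if $y,y'$ are close}.
\end{equation}
In particular, $u$ is continuous on each set $M_*\cap\{r>\delta\}$, and hence measurable.

\subsection{Regularity}
For $a\in\R$, let $F=e^{iau}$, extended by zero across $\partial M$. In a chart, the points $y$ and $y+h$ are close, or both outside $M$, except for $y$ in a set of measure $O(|h|)$. This follows from Lemma \ref{measure}. By \eqref{u},
\[
\int|F(y+h)-F(y)|\,dy\le C(1+|a|)|h|.
\]
So $F$ has bounded variation, and $dF$ is a measure of finite mass on $M$.

We use three standard facts about such functions \cite[Chapter 3]{AFP}. The measure $dF$ gives no mass to submanifolds of codimension two. Its restriction to a smooth hypersurface is conormal to that hypersurface. The density of its absolutely continuous part is the approximate differential of $F$.

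By means of the symplectic form, write the singular part of $dF$ as $w\,\varrho$. Here $\varrho$ is a finite positive measure and $w$ is a complex vector field with $|w|=1$. On $M_k$, the function $F\circ\beta^k$ is $F$ times a smooth function of modulus one. Since $\beta^k$ is a symplectic diffeomorphism from $M_k$ onto $M_{-k}$, it follows that
\[
\int_{M_k}|d\beta^kw|\,d\varrho=\varrho(M_{-k})\le\varrho(M),\qquad k\in\Z .
\]
Let $M^\pm=\bigcap_{\pm k>0}M_k$. By Fatou's lemma,
\begin{equation}\label{fatou}
\liminf_{k\to\pm\infty}|d\beta^kw|<\infty\qquad\varrho\text{-almost everywhere on }M^\pm .
\end{equation}
We now show that $\varrho=0$, treating three parts of $M$ in turn.
\begin{enumerate}
\item On $M^+\cap M^-$, \eqref{fatou} and \eqref{H2} would force $w=0$. So this set has no mass.
\item The set $M^-\setminus M^+$ lies in the hypersurfaces of Lemma \ref{singular} with $q<0$. There $w$ is a complex multiple of a real characteristic vector. By \eqref{H1}, $q$ tends to $-\infty$ along the backward iterates of this vector. By \eqref{fatou}, this set has no mass either. The set $M^+\setminus M^-$ is treated in the same way, with forward iterates.
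\item The remaining points lie on two hypersurfaces, one with $q<0$ and one with $q>0$. These have different characteristic directions, so they meet in codimension two, and their intersection has no mass.
\end{enumerate}

Thus $dF$ is absolutely continuous. By \eqref{u}, applied at density points of the sets $\{r>\delta\}$, its density is at most $C_1|a|$. The functions $(e^{iau}-1)/ia$ therefore have weak gradient bounded by $C_1$. Letting $a\to0$, we see that $u$ agrees almost everywhere with a locally Lipschitz function whose gradient is bounded by $C_1$. This function is bounded, because $\overline M$ is a compact manifold with smooth boundary. By continuity, it satisfies $u\circ\beta-u=f$ on all of $M_1$. \qed

\end{document}
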